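\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\bbar}{\bar\beta}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Temperature chaos for lattice polymers]{Temperature chaos and Gibbs measures\\ in directed polymer models on $\Z^d$}
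\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider directed polymers on $\Z^d$, $d\ge2$, at two different temperatures in the same i.i.d.\ environment. We prove temperature chaos: for any two distinct positive temperatures, the two paths are within bounded distance of each other for a vanishing fraction of their length. The weights need a moment bound and a density bounded below on some interval, and no solvability is used. The result covers point-to-point measures, point-to-line measures, and the semi-infinite Gibbs measures generated by Busemann functions. We also show that chaos occurs at length $n$ as soon as the temperature difference is large compared with $n^{-1/2}$ times the standard deviation of the free energy. This is the threshold predicted by Fisher and Huse. For the inverse-gamma polymer cooled from its solvable temperature, it gives chaos beyond $n^{-1/6}$.
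\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider directed polymers with bulk disorder on $\Z^d$, $d\ge2$. Each site carries an i.i.d.\ weight, and an up-right path collects the weights of the sites it visits. At inverse temperature $\beta$, the polymer measure favors a path by the exponential of $\beta$ times its total weight. This paper is about how that measure depends on $\beta$ when the weights are held fixed.

In strong disorder, which for $d=2$ means at every temperature \cite{CV06,Lac10}, the polymer is localized. Two paths sampled independently in the same environment keep finding the same favorable sites; see \cite{Com17,BC20}. One might expect a slightly colder polymer to use those sites too. Fisher and Huse \cite{FH91} predicted in 1991 that it does not: an arbitrarily small change of temperature should reorganize a long polymer completely. This phenomenon is called {\sl temperature chaos}. Their reasoning is that two competing routes of length $n$ have free energies that differ by $n^\chi$, where $\chi$ is the fluctuation exponent, while their entropies differ by $n^{1/2}$. So the ranking of the routes should be lost once
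\begin{equation}\label{FH}
|\beta'-\beta|\gg n^{\chi-1/2}.
\end{equation}
In the plane $\chi$ is believed to be $1/3$, and the threshold is $n^{-1/6}$.

The question arises naturally in the theory of polymer Gibbs measures. Janjigian and Rassoul-Agha \cite{JR20} constructed Busemann functions, and from them semi-infinite Gibbs measures, for general weights on $\Z^2$. Their construction puts a dense set of temperatures on one probability space. A good deal has since been learned about the dependence of these objects on the direction; see for example \cite{BFS,JRS26a,JRS26b}. Temperature chaos asks whether two such measures with the same direction and different temperatures follow the same route.

We now describe our results. Assume that the weights have more than $2d$ moments and that their law dominates a multiple of Lebesgue measure on some interval. Then for any two distinct positive temperatures, in any dimension, the overlap of the two paths tends to zero (Theorem \ref{th:chaos}). The convergence is uniform over boundary conditions that keep the endpoint away from the boundary of the orthant. As a consequence, the Gibbs measures of \cite{JR20} at different temperatures meet with density zero (Theorem \ref{th:Gibbs}). We also allow the temperature difference to shrink with $n$, and prove chaos in the whole range \eqref{FH}, with $n^\chi$ read as the standard deviation of the free energy of the hotter polymer (Theorem \ref{th:onset}). For the inverse-gamma polymer this gives the exponent $1/6$ (Corollary \ref{cor:IG}).

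The proof rests on one identity. Take a unit square and move the weights at its two side corners along the level curves of the {\sl colder} free energy. This motion preserves Lebesgue measure. We differentiate the {\sl hotter} free energy twice along it and integrate by parts. One side of the resulting identity is a sum of two nonnegative terms, one of which is $\beta'-\beta$ times a local overlap. The other side is the covariance of the hotter free energy with a local term. Since the motion leaves the colder free energy unchanged, it barely affects the colder polymer far from the square. This lets us show that the sum of the local terms over all squares has variance $O(n)$. The Cauchy--Schwarz inequality then produces the threshold \eqref{FH}.

Several questions are not resolved here. We do not treat purely atomic weights or zero temperature. We do not prove stability below the threshold \eqref{FH}, so we obtain one of the two bounds on the chaos exponent. Finally, our results concern the paths, and we do not show that the two free energies become independent.

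\subsection{Related works}

Temperature chaos was first proposed for spin glasses; see \cite{BM87}. For directed polymers it has been studied numerically and heuristically in \cite{FH91,SY02,dSB04}, among others. The closest rigorous work is the recent paper of Ganguly, Ginsburg, and Himwich \cite{GGH26}, which proves a form of temperature chaos for the $1+1$ dimensional continuum directed random polymer. That analysis takes place in a zero-temperature limit and uses the convergence of this solvable model to the directed landscape. We are not aware of an earlier proof for a lattice polymer at two fixed temperatures.

Among mean-field spin glasses, temperature chaos is known for certain mixed $p$-spin models \cite{CP13,Pan16,BSZ20}. It fails for pure spherical models at low temperature \cite{Sub17} and for the planar discrete Gaussian free field \cite{PZ21}. Thus it does not follow from small free energy fluctuations alone. Our argument also uses the short loops of the lattice.

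{\sl Disorder chaos}, in which the weights are partly resampled, is better understood. Chatterjee \cite{Cha14} showed that for Gaussian weights it is equivalent to sublinear variance. Its onset in last-passage percolation is studied in \cite{GH24,ADS24}. A change of temperature adds no new randomness, so these arguments do not apply to it.

Integrating by parts against a concentrated free energy is the mechanism behind the Ghirlanda--Guerra identities \cite{GG98} and their two-temperature versions \cite{CP13,Pan16}. The new ingredients here are the choice of a vector field tangent to the level sets of the other free energy, the sign in the resulting identity, and the variance estimate of Lemma \ref{lm:var}. The sublinear variance bound in Appendix \ref{app:var} follows the method of Benjamini, Kalai, and Schramm \cite{BKS03}, adapted to directed models in \cite{Cha14,Gra12,AZ13}. We include a proof because we need general weights and uniformity in the boundary condition.

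\subsection{Organization}
Section \ref{sec:setting} introduces the model and Section \ref{sec:results} states the results. Section \ref{sec:flow} proves the identity and deduces that the two polymers share few corners. Section \ref{sec:overlap} passes from corners to overlaps. The appendices contain the variance bound and a coarse-graining lemma.

\section{Setting}\label{sec:setting}

\subsection{Notation}
Fix $d\ge2$. We write $|x|$ for the $\ell^1$ norm, $e_1,\dots,e_d$ for the standard basis, and $\V_n=\{x\in\Z_+^d:|x|=n\}$ for {\sl level} $n$. Paths $x_{0,n}=(x_0,\dots,x_n)$ take steps in $\{e_1,\dots,e_d\}$ and start at $0$ unless stated otherwise. For $\delta>0$ let
\[\cC_{n,\delta}=\{x\in\V_n:x\cdot e_i\ge\delta n\text{ for all }i\}.\]

The weights $\w=(\w_x)_{x\in\Z^d}$ are i.i.d.\ under $\P$ with law $\mu$. The shifts are $(T_y\w)_x=\w_{x+y}$. We assume throughout that
\begin{align}
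&\E|\w_0|^p<\infty\quad\text{for some }p>2d,\label{A1}\\
&\mu(B)\ge c_0\,\mathrm{Leb}(B)\quad\text{for some $c_0>0$, some open interval $I$, and all Borel }B\subset I.\label{A2}
\end{align}
Condition \eqref{A2} holds whenever $\mu$ has a component with a continuous density.

We use Martin's bound for greedy lattice animals \cite{Mar02}: for i.i.d.\ nonnegative $(\zeta_x)$, the expected maximal weight of a connected set of $n$ sites containing $0$ is at most $C_d\,n\int_0^\infty\P(\zeta_0>s)^{1/d}\,ds$. By Markov's inequality, for each $q>d$,
\begin{equation}\label{greedy}
\E\max_{x_{0,n}}\sum_{t=0}^n\zeta_{x_t}\le C_{d,q}\,n\,\|\zeta_0\|_q,\qquad n\ge1.
\end{equation}

\subsection{Finite polymer measures}
A {\sl boundary condition} at level $n$ is a function $g:\V_n\to[0,\infty)$ that is not identically zero. For $\beta\in(0,\infty)$ the partition function, free energy, and polymer measure are
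\[
Z^\beta_g=\sum_{x_{0,n}}g(x_n)\,e^{\beta\sum_{t<n}\w_{x_t}},\qquad
F^\beta_g=\frac1\beta\log Z^\beta_g,\qquad
Q^\beta_g(x_{0,n})=\frac{g(x_n)\,e^{\beta\sum_{t<n}\w_{x_t}}}{Z^\beta_g}.
\]
The choice $g=\one_{\{x\}}$ gives the {\sl point-to-point} quantities $Z^\beta_{0,x}$, $F^\beta_{0,x}$, and $Q^\beta_{0,x}$. Other starting points are defined by translation. The choice $g(x)=e^{\beta h\cdot x}$ gives the {\sl point-to-line} measure with tilt $h\in\R^d$.

The random path is denoted by $X$. A site inside a probability stands for the event that $X$ visits it. For instance, $Q(u,v)$ is the probability of visiting both $u$ and $v$. Under $Q^\beta_g$ the path is a Markov chain, and so is its time reversal.

For $R\ge0$, the mean {\sl overlap} of two polymers in the same environment is
\[
\cO_{n,R}(\beta,g;\beta',g')=\frac1n\sum_{t=0}^{n-1}\E\Bigl[Q^\beta_g\otimes Q^{\beta'}_{g'}\bigl\{|X_t-X'_t|\le R\bigr\}\Bigr].
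\]
For $R=0$ this is the expected fraction of sites that the two paths share.

\subsection{Limiting free energy}
There is a continuous, concave, $1$-homogeneous function $\Lambda^\beta:\R_+^d\to\R$ such that
\begin{equation}\label{shape}
\lim_{n\to\infty}\frac1n\max_{x\in\V_n}\bigl|F^\beta_{0,x}-\Lambda^\beta(x)\bigr|=0\qquad\P\text{-almost surely}.
\end{equation}
See \cite{RS14,Mar04} and \cite[Section 2.3]{JR20}. This does not need \eqref{A2}. By superadditivity, $N^{-1}\E F^\beta_{0,Nx}\to\Lambda^\beta(x)$ and $\E F^\beta_{0,x}\le\Lambda^\beta(x)$ for $x\in\Z_+^d$. Concavity and homogeneity give $\Lambda^\beta(x+y)\ge\Lambda^\beta(x)+\Lambda^\beta(y)$.

\subsection{Semi-infinite polymer measures}
A probability measure $\Pi$ on semi-infinite paths is a {\sl Gibbs measure} at inverse temperature $\beta$ if, for every $n$, the conditional law of $X_{0,n}$ given $X_n=x$ is $Q^\beta_{0,x}$. The law of $X_{0,n}$ is then $Q^\beta_{g_n}$ for some boundary condition $g_n$, which is determined up to a constant factor.

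\begin{definition}
Let $\Pi$ and $\Pi'$ be random Gibbs measures, possibly defined on an extension of the probability space. The pair is {\sl forward-adapted} if for each $n$ the boundary conditions $(g_n,g_n')$ can be chosen jointly independent of the weights at levels $0,\dots,n-1$. The measure $\Pi$ is {\sl interior} if, almost surely, $\Pi\{\varliminf_n X_n\cdot e_i/n>0\text{ for all }i\}=1$.
\end{definition}

\section{Main results}\label{sec:results}

\subsection{Chaos at fixed temperatures}

\begin{theorem}\label{th:chaos}
Fix $0<\beta<\beta'<\infty$, $\delta>0$, and $R\ge0$. Then
\[
\lim_{n\to\infty}\ \sup_{g,g'}\ \cO_{n,R}(\beta,g;\beta',g')=0,
\]
where the supremum is over boundary conditions supported in $\cC_{n,\delta}$.
\end{theorem}

Some restriction on the boundary conditions is necessary, since two polymers pinned at $ne_1$ coincide. The standard polymer measures are all covered.

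\begin{corollary}\label{cor:standard}
Fix distinct $\beta,\beta'\in(0,\infty)$ and $R\ge0$. The overlap $\cO_{n,R}$ tends to $0$ in each of the following cases.
\begin{enumerate}
\item[(a)] Both polymers are pinned at $x_n\in\V_n$, and $x_n/n$ converges to a point with positive coordinates.
\item[(b)] Both polymers are point-to-line, with arbitrary fixed tilts $h,h'\in\R^d$.
\end{enumerate}
\end{corollary}

\subsection{The onset of chaos}
For $\beta<\beta'$ and a boundary condition $g$ at level $n$, put
\[
S_n=\frac{\sqrt{\Var F^\beta_g}}{(\beta'-\beta)\sqrt n}.
\]
Only the hotter free energy enters this ratio. If $\Var F^\beta_g$ is of order $n^{2\chi}$, then $S_n\to0$ is exactly condition \eqref{FH}.

\begin{theorem}\label{th:onset}
Fix $0<\beta<\bbar<\infty$, $\delta>0$, $R\ge0$, and $\e>0$. There exist $C$ and $n_0$ such that for all $n\ge n_0$, all $\beta'\in(\beta,\bbar]$, and all $g,g'$ supported in $\cC_{n,\delta}$,
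\[
\cO_{n,R}(\beta,g;\beta',g')\le\e+C\,S_n^{1/4}.
\]
\end{theorem}

In the inverse-gamma polymer of \cite{Sep12}, $d=2$ and $e^{-\w_0}$ has a gamma distribution. This model is exactly solvable at $\beta=1$.

\begin{corollary}\label{cor:IG}
In the inverse-gamma polymer, let $\beta_N>1$ be a bounded sequence such that $N^{1/6}(\beta_N-1)\to\infty$. Then for every $R\ge0$, the overlap $\cO_{2N,R}$ of $Q^1_{0,(N,N)}$ and $Q^{\beta_N}_{0,(N,N)}$ tends to $0$.
\end{corollary}

Behind these results is the following finite-volume inequality, which holds for all boundary conditions. It bounds the density of corners of the colder path that the hotter path visits.

\begin{theorem}\label{th:corners}
For $\bbar,L<\infty$ there exists $C=C(\mu,\bbar,L)$ such that for all $n\ge2$, all $0<\beta<\beta'\le\bbar$, and all boundary conditions $g,g'$ at level $n$,
\[
\frac1n\sum_{\substack{u\in\Z_+^d\\|u|\le n-2}}\E\Bigl[\one\bigl\{|\w_{u+e_1}|\vee|\w_{u+e_2}|\le L\bigr\}\,Q^\beta_g(u+e_1)\,Q^{\beta'}_{g'}(u,u+e_1,u+e_1+e_2)\Bigr]\le C\,S_n^{1/4}.
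\]
\end{theorem}

\subsection{Semi-infinite polymer measures}

\begin{theorem}\label{th:Gibbs}
Let $(\Pi,\Pi')$ be a forward-adapted pair of interior Gibbs measures at distinct inverse temperatures $\beta,\beta'\in(0,\infty)$. Then for every $R\ge0$,
\[
\lim_{n\to\infty}\frac1n\sum_{t=0}^{n-1}\E\bigl[\Pi\otimes\Pi'\{|X_t-X_t'|\le R\}\bigr]=0.
\]
For $d=2$ this applies to the Gibbs measures generated by the Busemann functions $B^{\beta,h\pm}$ and $B^{\beta',h'\pm}$ of \cite{JR20}, for all fixed admissible tilts $h,h'$ and either choice of signs.
\end{theorem}

\section{A flow along the level sets of the free energy}\label{sec:flow}

In this section we prove Theorem \ref{th:corners}. Fix $n\ge2$, $0<\beta<\beta'\le\bbar$, and $g,g'$. Abbreviate
\[Q=Q^\beta_g,\qquad F=F^\beta_g,\qquad Q'=Q^{\beta'}_{g'},\qquad F'=F^{\beta'}_{g'}.\]
Constants $C$ depend only on $\mu$ and $\bbar$. Sums over $u$ and $v$ run over $\{u\in\Z_+^d:|u|\le n-2\}$.

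\subsection{The identity}
For such a site $u$, let $u_1=u+e_1$, $u_2=u+e_2$, and $u^+=u+e_1+e_2$. For $i\in\{1,2\}$ set
\[
\pi_i=Q(u_i),\qquad\pi_i'=Q'(u_i),\qquad\kappa_i=Q'(u,u_i,u^+),\qquad\kappa=\kappa_1\kappa_2.
\]
We display the dependence on $u$ only when it is needed. Write $\partial_i$ for the derivative in $\w_{u_i}$. For any set of paths $E$,
\begin{equation}\label{deriv}
\partial_iF=\pi_i\qquad\text{and}\qquad\partial_iQ(E)=\beta\bigl(Q(E,u_i)-\pi_iQ(E)\bigr),
\end{equation}
and the same formulas hold with primes. Define
\[
\cA=\cA_u=\pi_2'\,\partial_1-\pi_1'\,\partial_2\qquad\text{and}\qquad D=\cA F=\pi_1\pi_2'-\pi_2\pi_1'.
\]
Thus $\cA$ is the Hamiltonian vector field of $F'$ in the plane of $(\w_{u_1},\w_{u_2})$. It is divergence-free and $\cA F'=0$. By \eqref{deriv},
\begin{equation}\label{AQ}
\cA Q'(E)=\beta'\bigl(\pi_2'\,Q'(E,u_1)-\pi_1'\,Q'(E,u_2)\bigr).
\end{equation}

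\begin{lemma}\label{lm:calc}
We have $\cA\pi_1'=-\cA\pi_2'=\beta'\pi_1'\pi_2'$, $\ \cA\kappa=\beta'(\pi_2'-\pi_1')\kappa$, and
\begin{equation}\label{AD}
\cA D=-(\beta'-\beta)\,\pi_1'\pi_2'(\pi_1+\pi_2)-\beta D^2+\beta(\pi_2'-\pi_1')D.
\end{equation}
\end{lemma}

\begin{proof}
No path visits both $u_1$ and $u_2$. Hence \eqref{AQ} gives the formulas for $\cA\pi_i'$. It also gives $\cA\kappa_1=\beta'\pi_2'\kappa_1$ and $\cA\kappa_2=-\beta'\pi_1'\kappa_2$, and so the formula for $\cA\kappa$. From \eqref{deriv},
\[
\cA\pi_1=\beta\pi_1(\pi_2'-D)\qquad\text{and}\qquad\cA\pi_2=-\beta\pi_2(\pi_1'+D).
\]
The product rule now yields
\[
\cA D=-\beta'\pi_1'\pi_2'(\pi_1+\pi_2)+\beta\bigl(\pi_1(\pi_2')^2+\pi_2(\pi_1')^2\bigr)-\beta D^2.
\]
Finally, $\pi_1(\pi_2')^2+\pi_2(\pi_1')^2=\pi_1'\pi_2'(\pi_1+\pi_2)+(\pi_2'-\pi_1')D$.
\end{proof}

We may assume that the interval $I$ in \eqref{A2} is bounded. Let $\varrho\le1/c_0$ be the density of Lebesgue measure on $I$ with respect to $\mu$. Fix a smooth probability density $\varphi_0$ with compact support in $I$. Put
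\[
\theta=\theta_u=\varrho(\w_{u_1})\varrho(\w_{u_2})\qquad\text{and}\qquad\varphi=\varphi_0(\w_{u_1})\varphi_0(\w_{u_2}).
\]
Inside an expectation, the factor $\theta$ replaces the law of $(\w_{u_1},\w_{u_2})$ by Lebesgue measure on $I^2$. Since $\cA$ is divergence-free,
\begin{equation}\label{IBP}
\E[\theta\,G\,\cA H]=-\E[\theta\,H\,\cA G]
\end{equation}
whenever $G$ and $H$ are smooth in these two weights, $G$ is compactly supported in $I^2$, and the integrands are integrable. Below, all functions are bounded except $F$, which is square-integrable.

Define
\begin{align*}
\psi_u&=\cA(\varphi\kappa)+\beta(\pi_2'-\pi_1')\varphi\kappa
=\kappa\bigl(\pi_2'\,\partial_1\varphi-\pi_1'\,\partial_2\varphi+(\beta+\beta')(\pi_2'-\pi_1')\varphi\bigr),\\
\Delta_u&=\theta_u\,\cA_u\psi_u.
\end{align*}
Neither $\psi_u$ nor $\Delta_u$ involves the hotter polymer measure.

\begin{lemma}\label{lm:id}
We have $\E\Delta_u=0$ and
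\[
\E\Bigl[\theta\varphi\kappa\Bigl((\beta'-\beta)\,\pi_1'\pi_2'(\pi_1+\pi_2)+\beta D^2\Bigr)\Bigr]=-\E[F\Delta_u].
\]
\end{lemma}

\begin{proof}
The first claim is \eqref{IBP} with $G=\psi_u$ and $H=1$. Next, \eqref{IBP} gives
\[\E[\theta\varphi\kappa\,\cA D]=-\E[\theta D\,\cA(\varphi\kappa)].\]
Substituting \eqref{AD} shows that the left side of the claimed identity equals $\E[\theta\psi_uD]$. Since $D=\cA F$, another application of \eqref{IBP} turns this into $-\E[F\Delta_u]$.
\end{proof}

\subsection{Variance of the sum of the local terms}

\begin{lemma}\label{lm:var}
$\E\bigl[(\sum_u\Delta_u)^2\bigr]\le Cn$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:calc}, $\Delta_v$ equals $\kappa(v)$ times a polynomial of fixed degree in $\pi_1'(v)$ and $\pi_2'(v)$. The coefficients of this polynomial are bounded functions of $(\w_{v_1},\w_{v_2})$. In particular,
\[|\Delta_u|+|\theta_u\psi_u|\le C\kappa(u).\]
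For each $u$ there are at most three sites $v$ such that $\{u_1,u_2\}$ and $\{v_1,v_2\}$ intersect. Since $\sum_u\kappa(u)\le\sum_u\pi_1'(u)\le n$, these pairs contribute at most $Cn$.

For any other pair, \eqref{IBP} gives $\E[\Delta_u\Delta_v]=-\E[\theta_u\psi_u\,\cA_u\Delta_v]$, and $\cA_u$ does not act on the coefficients of $\Delta_v$. Let $\cE_v$ consist of the four events whose $Q'$-probabilities are $\pi_1'(v)$, $\pi_2'(v)$, $\kappa_1(v)$, and $\kappa_2(v)$. Then
\[|\cA_u\Delta_v|\le C\sum_{E\in\cE_v}|\cA_uQ'(E)|.\]
It therefore suffices to prove that in every environment
\begin{equation}\label{goal}
\sum_u\kappa(u)\sum_v\sum_{E\in\cE_v}|\cA_uQ'(E)|\le Cn.
\end{equation}

{\sl Step 1: a coupling.} Let $X^1$ and $X^2$ be independent with law $Q'$. Write $\mathbf P$ and $\mathbf E$ for their joint law and its expectation. Fix $u$, let $s=|u|+1$, and put
\[\Gamma_u=\{X^1_s=u_1,\ X^2_s=u_2\}.\]
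On $\Gamma_u$, let $J_s$ be the maximal interval of times containing $s$ on which the two paths differ. We claim that
\begin{equation}\label{couple}
\sum_v\sum_{E\in\cE_v}|\cA_uQ'(E)|\le24\beta'\,\mathbf E\bigl[|J_s|\,\one_{\Gamma_u}\bigr].
\end{equation}
If $\pi_1'\pi_2'=0$, the left side vanishes by \eqref{AQ}. Otherwise \eqref{AQ} reads
\[
\cA_uQ'(E)=\beta'\,\mathbf P(\Gamma_u)\bigl(Q'(E\,|\,u_1)-Q'(E\,|\,u_2)\bigr).
\]
Condition on $\Gamma_u$. Let $Y$ be the path that follows $X^2$ during $J_s$ and follows $X^1$ at all other times. The parts of the paths before and after time $s$ are conditionally independent Markov chains, run backward and forward from $s$. By the strong Markov property at the first meeting in each direction, $Y$ has law $Q'(\,\cdot\,|\,u_2)$. The path $X^1$ has law $Q'(\,\cdot\,|\,u_1)$.

For each level $t$, a path belongs to at most four of the events in the families $\cE_v$, $v\in\V_t$. Which ones it belongs to depends only on its positions at times $t$, $t+1$, and $t+2$. So $X^1$ and $Y$ belong to the same events except on at most $|J_s|+2\le3|J_s|$ levels. This proves \eqref{couple}.

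{\sl Step 2: counting.} By \eqref{couple}, the left side of \eqref{goal} is at most
\begin{equation}\label{count}
24\beta'\sum_{t=0}^n\ \sum_{s=1}^{n-1}\ \sum_{u\in\V_{s-1}}\kappa(u)\,\mathbf P\bigl(\Gamma_u,\ t\in J_s\bigr).
\end{equation}
Fix $t$ and consider first $s\ge t$. The event $\Gamma_u\cap\{t\in J_s\}$ is determined by the two paths up to time $s$. Given this event, both paths step to $u^+$ with probability
\[Q'(u^+\,|\,u_1)\,Q'(u^+\,|\,u_2)\ge\kappa(u).\]
Hence the summand in \eqref{count} is at most the probability that $\Gamma_u$ occurs and that $s+1$ is the first meeting time from $t$ onward. These events are disjoint for different $(s,u)$, so the terms with $s\ge t$ add up to at most $1$.

The terms with $s<t$ also add up to at most $1$. This follows from the same argument for the reversed chains, using $Q'(u\,|\,u_1)\,Q'(u\,|\,u_2)\ge\kappa(u)$. Thus \eqref{count} is at most $48\beta'(n+1)$, and \eqref{goal} follows.
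\end{proof}

\begin{proof}[Proof of Theorem \ref{th:corners}]
Sum the identity of Lemma \ref{lm:id} over $u$ and drop the term $\beta D^2$. Since $\E\Delta_u=0$, the Cauchy--Schwarz inequality and Lemma \ref{lm:var} give
\begin{equation}\label{CS}
\frac1n\sum_u\E\bigl[\theta\varphi\kappa\,\pi_1'\pi_2'\pi_1\bigr]\le\frac{C\sqrt{n\Var F}}{(\beta'-\beta)\,n}=C\,S_n.
\end{equation}

Increase $L$ so that $I\subset[-L,L]$, and let $B_u=\{|\w_{u_1}|\vee|\w_{u_2}|\le L\}$. We have $\pi_i'\ge\kappa_i$ and $\kappa_2=\kappa_1e^{\beta'(\w_{u_2}-\w_{u_1})}$. So $\kappa\pi_1'\pi_2'\ge e^{-4\bbar L}\kappa_1^4$ on $B_u$.

Changing $(\w_{u_1},\w_{u_2})$ within $[-L,L]^2$ changes any $Q$- or $Q'$-probability by a factor of at most $e^{4\bbar L}$. The factor $\theta\varphi$ resamples these two weights from the density $\varphi_0\otimes\varphi_0$. Therefore
\[
\E\bigl[\one_{B_u}\kappa_1^4\pi_1\bigr]\le e^{20\bbar L}\,\E\bigl[\theta\varphi\,\kappa_1^4\pi_1\bigr]\le e^{24\bbar L}\,\E\bigl[\theta\varphi\kappa\,\pi_1'\pi_2'\pi_1\bigr].
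\]
Since $\sum_u\pi_1(u)\le n$, H\"older's inequality and \eqref{CS} give
\[
\frac1n\sum_u\E\bigl[\one_{B_u}\kappa_1\pi_1\bigr]\le\Bigl(\frac1n\sum_u\E\bigl[\one_{B_u}\kappa_1^4\pi_1\bigr]\Bigr)^{1/4}\le C\,e^{6\bbar L}S_n^{1/4}.\qedhere
\]
\end{proof}

\section{From corners to overlaps}\label{sec:overlap}

We need two lemmas about a single polymer. Their proofs are in the appendices.

\begin{lemma}\label{lm:super}
For $\beta\in(0,\infty)$ and $\delta>0$ we have $\sup_g\Var F^\beta_g=o(n)$, where the supremum is over boundary conditions supported in $\cC_{n,\delta}$.
\end{lemma}

For $K\ge1$, a {\sl $K$-block} of a path $x_{0,n}$ is a segment $x_{jK,(j+1)K}$ with $(j+1)K\le n$. Call it {\sl deficient} if one of the steps $e_1,\dots,e_d$ does not occur in it.

\begin{lemma}\label{lm:turns}
Fix $0<\beta_0<\bbar<\infty$ and $\delta,\e>0$. There exist $K$ and $n_0$ such that for all $n\ge n_0$, all $\beta\in[\beta_0,\bbar]$, and all $g$ supported in $\cC_{n,\delta}$,
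\[
\E\,Q^\beta_g\bigl\{X\text{ has more than $\e n/K$ deficient $K$-blocks}\bigr\}\le\e.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:onset}]
We may assume that $R$ is an integer. Apply Lemma \ref{lm:turns} on $[\beta,\bbar]$ with $\e_1=\e/(4R+12)$ to obtain $K$. Let $M=(R+2)K$.

Call a time $t$ {\sl regular} for a path if $t+M\le n$ and each $e_i$ occurs at least $R+1$ times among the $M$ steps after time $t$. When $t+M\le n$, these steps contain at least $R+1$ complete $K$-blocks. So a path with $m$ deficient blocks has at most $M(m+1)$ irregular times. For each of the two polymers, the expected fraction of irregular times is then at most $(R+3)\e_1+M/n$. For large $n$ the two fractions add up to at most $3\e/4$.

Call a site $z$ {\sl tame} if $|\w_y|\le L$ for all $y$ within $\ell^\infty$-distance $M+R$ of $z$. Apply \eqref{greedy} to the finitely many relevant shifts of the field $\one\{|\w_y|>L\}$. This lets us choose $L$ so that the expected fraction of times at which $X$ is not at a tame site is at most $\e/4$.

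It remains to bound the contribution of the times $t$ that are regular for both paths and at which $X_t=z$ is tame and $X_t'=z'$ satisfies $|z-z'|\le R$. Let $u=z\vee z'$ be the coordinatewise maximum. All coordinates of $u^+-z$ and $u^+-z'$ lie in $[0,R+1]$. By regularity, the next $M$ steps of either path can be permuted so that the path visits $u$, $u_1$, and $u^+$.

The permutation leaves the path unchanged from time $t+M$ on. It changes the collected weight by at most $2ML$, and at most $d^M$ paths have the same image. With $C_1=d^Me^{2\bbar ML}$ and the notation of Section \ref{sec:flow}, we get
\[
Q\{X_t=z,\ t\text{ regular}\}\le C_1\pi_1(u)\qquad\text{and}\qquad Q'\{X'_t=z',\ t\text{ regular}\}\le C_1\kappa_1(u).
\]
Tameness of $z$ implies $B_u$, and each $u$ arises from at most $(R+1)^{2d}$ pairs $(z,z')$. Altogether,
\[
\cO_{n,R}(\beta,g;\beta',g')\le\e+\frac{(R+1)^{2d}C_1^2}{n}\sum_u\E\bigl[\one_{B_u}\kappa_1(u)\pi_1(u)\bigr].
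\]
Now apply Theorem \ref{th:corners}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chaos}]
By Lemma \ref{lm:super}, $S_n\to0$ uniformly in $g$. Apply Theorem \ref{th:onset} and let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:IG}]
Assumptions \eqref{A1} and \eqref{A2} hold for this model. By \cite{BSS24}, $\Var F^1_{0,(N,N)}\le CN^{2/3}$. Hence $S_{2N}\le CN^{-1/6}/(\beta_N-1)\to0$, and Theorem \ref{th:onset} applies.
\end{proof}

For the remaining results, let $o_{n,\delta}$ denote the supremum in Theorem \ref{th:chaos}. Conditioning $Q^\beta_g$ on $\{X_n\in\cC_{n,\delta}\}$ amounts to restricting $g$ to $\cC_{n,\delta}$. So for arbitrary boundary conditions,
\begin{equation}\label{restrict}
\cO_{n,R}(\beta,g;\beta',g')\le o_{n,\delta}+\E\,Q^\beta_g\{X_n\notin\cC_{n,\delta}\}+\E\,Q^{\beta'}_{g'}\{X_n\notin\cC_{n,\delta}\}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:standard}]
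Part (a) is a special case of Theorem \ref{th:chaos}. For (b), \eqref{shape} implies that $X_n/n$ concentrates on the compact set of maximizers of $\Lambda^\beta(\xi)+h\cdot\xi$ over $\{\xi\in\R_+^d:|\xi|=1\}$. If $\xi\cdot e_i=0$, then Lemma \ref{lm:face} shows that $(\xi+se_i)/(1+s)$ gives a strictly larger value for small $s>0$. So all maximizers have positive coordinates. The same holds for $(\beta',h')$. Hence for small $\delta$ the right side of \eqref{restrict} tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Gibbs}]
Given $(g_n,g_n')$, the weights at levels $0,\dots,n-1$ are still i.i.d.\ with law $\mu$. Apply \eqref{restrict} conditionally and then average. Let $n\to\infty$ and then $\delta\to0$. The last two terms of \eqref{restrict} vanish in this limit because the measures are interior.

Now let $d=2$. The Busemann functions of \cite[Section 4.1]{JR20} are constructed jointly for all inverse temperatures in a prescribed countable dense set, which we take to contain $\beta$ and $\beta'$. The Gibbs measure generated by $B=B^{\beta,h\pm}$ gives the path $x_{0,n}$ probability
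\[\exp\Bigl\{\beta\sum_{t<n}\w_{x_t}-\beta B(0,x_n)\Bigr\}.\]
By the cocycle property we may take $g_n(x)=e^{\beta B(x,(n,n))}$. The existence theorem in that section states that the variables $B(x,y)$, with $|x|=n$ and $y\ge x$, are independent of the weights below level $n$, jointly over all temperatures and tilts. So the pair is forward-adapted. By \cite[Section 5]{JR20}, each measure is almost surely directed into a closed interval of directions that contains neither $e_1$ nor $e_2$. So each is interior.
\end{proof}

\appendix

\section{Sublinear variance}\label{app:var}

In this appendix $\beta$ and $\delta$ are fixed and we drop $\beta$ from the notation. Constants may depend on $\mu$, $d$, $\beta$, and $\delta$. All estimates are uniform over $g$ supported in $\cC_{n,\delta}$, and $n$ is large.

\begin{lemma}\label{lm:shift}
For fixed $j\ge1$ and $y=j(e_1-e_2)$, we have $\E|F_g-F_g\circ T_y|=o(\sqrt n)$.
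\end{lemma}

\begin{proof}
{\sl Step 1: deleting a hyperplane.} Let $f\not\equiv0$ be a nonnegative function supported on points $x\in\Z_+^d$ of a single level at most $n$, with $x\cdot e_i\ge\delta n/2$. We claim that
\begin{equation}\label{delete}
\E\log\sum_xf(x)Z_{0,x}\le\E\log\sum_xf(x)Z_{0,x-e_i}+C.
\end{equation}
For an integer $1\le\ell<\delta n/2$, let $\w^\ell$ be the environment with the hyperplane $\{z\cdot e_i=\ell\}$ deleted. That is, $\w^\ell_z=\w_z$ if $z\cdot e_i<\ell$, and $\w^\ell_z=\w_{z+e_i}$ otherwise. It has the same law as $\w$.

For a path $\gamma$ from $0$ to $x$, let $N_\ell$ be its number of sites in the deleted hyperplane. Remove the step by which $\gamma$ enters this hyperplane. The result is a path from $0$ to $x-e_i$. Its weight in $\w^\ell$ differs from the weight of $\gamma$ in $\w$ by at most
\[W_\ell=\sum_{z\in\gamma:\,z\cdot e_i=\ell}\bigl(|\w_z|+|\w_{z-e_i}|\bigr).\]
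Exactly $N_{\ell-1}+N_\ell-1$ paths have the same image as $\gamma$. By Jensen's inequality,
\[
\log\sum_xf(x)Z_{0,x-e_i}(\w^\ell)\ge\log\sum_xf(x)Z_{0,x}(\w)-E^{Q_f}\bigl[\beta W_\ell+N_{\ell-1}+N_\ell\bigr].
\]
By \eqref{greedy}, the last terms have total expectation at most $Cn$ when summed over $\ell$. Averaging over $\ell$ gives \eqref{delete}.

{\sl Step 2: comparison.} Let
\[G=\beta^{-1}\log\sum_xg(x)Z_{je_1,\,x-je_2}.\]
Applying \eqref{delete} $2j$ times gives $\E[F_g\circ T_y]=\E F_g\le\E G+Cj$.

Let $W$ be the maximum of $|\w_z|$ over $z\in[-j,n+j]^d$. By \eqref{A1}, $\E W\le Cn^{d/p}=o(\sqrt n)$. A path from $je_1$ to $x-je_2$ can be extended by straight segments to a path from $0$ to $x$. It can also be extended to a path from $y$ to $x+y$. Hence both $F_g$ and $F_g\circ T_y$ are at least $G-2jW$. So each of them is within $Cj+4j\,\E W$ of $G$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:super}]
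Write $F=F_g$ and $Q=Q_g$. Set $Q(z)=0$ for sites $z$ whose weight does not appear in $F$. Let $F^z$ be the value of $F$ after $\w_z$ is replaced by $\w_z'$. By convexity,
\begin{equation}\label{convex}
(F-F^z)_+\le Q(z)\,|\w_z-\w_z'|.
\end{equation}
Let $\nabla_zF=F-\E_zF$, where $\E_z$ integrates out $\w_z$. Put $a_z=\E[Q(z)(1+\w_z^2)]$. Take $\w_z'$ to be an independent copy of $\w_z$. Then \eqref{convex}, symmetry, and \eqref{greedy} with $q=p/2$ give
\begin{equation}\label{influence}
\|\nabla_zF\|_2^2\le Ca_z,\qquad\|\nabla_zF\|_1\le C\sqrt{a_z\,\E Q(z)},\qquad\sum_za_z\le Cn.
\end{equation}
In particular, $\Var F\le Cn$ by the Efron--Stein inequality.

{\sl Step 1: discretization.} For an integer $L$, partition $\R$ into the intervals of length $1/L$ that tile $[-L,L)$ and two tails. Let $\cG$ be the $\sigma$-algebra that records the cell of each weight, and let $f=\E[F\,|\,\cG]$.

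Apply the Efron--Stein inequality conditionally on $\cG$, with $\w_z'$ resampled within the cell of $\w_z$. Put $\zeta_z=\E[(\w_z-\w_z')^2\,|\,\w_z]$. By \eqref{convex} and \eqref{greedy},
\[
\E\Var(F\,|\,\cG)\le\sum_z\E[Q(z)\zeta_z]\le Cn\|\zeta_0\|_{p/2}\le Cn\Bigl(L^{-2}+4\bigl\|\w_0^2\one\{|\w_0|\ge L\}\bigr\|_{p/2}\Bigr)=:\e_Ln.
\]
Here $\e_L\to0$ as $L\to\infty$. Since $\nabla_zf=\E[\nabla_zF\,|\,\cG]$, the bounds \eqref{influence} hold for $f$ as well. So does Lemma \ref{lm:shift}.

{\sl Step 2: hypercontractivity.} The function $f$ depends on finitely many i.i.d.\ variables, each taking finitely many values. Let $P_k$ be the projection onto the terms of degrees $1,\dots,k$ in its Efron--Stein decomposition. Then
\[
\Var f\le\|P_kf\|_2^2+\frac1k\sum_z\|\nabla_zf\|_2^2\le\|P_kf\|_2^2+\frac{Cn}k.
\]
Hypercontractivity on finite product spaces \cite[Chapter 10]{OD14} gives a constant $A$, depending only on $L$ and $\mu$, such that for every $\cG$-measurable $H$,
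\begin{equation}\label{hyper}
\|P_kH\|_2^2\le A^k\|H\|_{4/3}^2\le A^k\|H\|_1\|H\|_2.
\end{equation}

Fix $m$. Let $y_j=j(e_1-e_2)$ and $\bar f=m^{-1}\sum_{j=0}^{m-1}f\circ T_{y_j}$. By \eqref{hyper}, Lemma \ref{lm:shift}, and $\Var f\le Cn$,
\[\|P_k(f-\bar f)\|_2^2=o(n).\]
Let $\bar a_z=m^{-1}\sum_ja_{z-y_j}$. The sites $z-y_j$ lie on one level, so $\sum_jQ(z-y_j)\le1$. Then \eqref{influence} and the Cauchy--Schwarz inequality give
\[\|\nabla_z\bar f\|_2\le C\sqrt{\bar a_z}\qquad\text{and}\qquad\|\nabla_z\bar f\|_1\le C\sqrt{\bar a_z/m}.\]
By \eqref{hyper} again,
\[
\|P_k\bar f\|_2^2\le\sum_z\|P_k\nabla_z\bar f\|_2^2\le\frac{CA^k}{\sqrt m}\sum_z\bar a_z\le\frac{CA^kn}{\sqrt m}.
\]
We have shown that
\[\varlimsup_{n\to\infty}\ \sup_g\ \frac{\Var F_g}{n}\le\e_L+\frac Ck+\frac{CA^k}{\sqrt m}.\]
Let $m\to\infty$, then $k\to\infty$, and then $L\to\infty$.
\end{proof}

\section{Auxiliary lemmas}

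The first lemma records the entropy gained by leaving a face of the orthant.

\begin{lemma}\label{lm:face}
If $u\in\R_+^d\setminus\{0\}$, $u\cdot e_i=0$, and $s>0$, then
\[
\Lambda^\beta(u+se_i)\ge\Lambda^\beta(u)+s\,\E\w_0+\beta^{-1}s\log(|u|/s).
\]
\end{lemma}

\begin{proof}
First let $u$ and $s$ be integer valued. Classify the paths from $0$ to $u+se_i$ by the set $J$ of times from which they take an $e_i$-step. There are $\binom{|u|+s}{s}\ge(|u|/s)^s$ classes.

Within one class, replace the weights on the levels in $J$ by their mean. By convexity, this does not increase the expected free energy of the class. The resulting free energy has the law of $F^\beta_{0,u}+s\,\E\w_0$. The inequality between arithmetic and geometric means now gives
\[
\E F^\beta_{0,u+se_i}\ge\E F^\beta_{0,u}+s\,\E\w_0+\beta^{-1}s\log(|u|/s).
\]
Apply this to $(Nu,Ns)$, divide by $N$, and let $N\to\infty$. Homogeneity and continuity extend the result to real $u$ and $s$.
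\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:turns}]
Let $\w^L$ be the weights truncated to $[-L,L]$. Let $F^L$ and $\Lambda_L$ be the corresponding free energies at inverse temperature $\beta$. By \eqref{greedy}, there is a constant $C_0\ge\E|\w_0|$ such that $|\Lambda_L(y)|\le C_0|y|$ for all $L$ and all $\beta\ge\beta_0$.

{\sl Step 1: a gap.} The {\sl skeleton} of a path is its sequence $y_0,y_1,\dots$ of positions at the times $0,K,2K,\dots$ and $n$. Consider a path that ends at $x\in\cC_{n,\delta}$ and has more than $\e n/K$ deficient blocks. For some $i$, the blocks without an $e_i$-step have a total displacement $u$ with $|u|\ge\e n/d$. Let $v=x-u$ and $s=v\cdot e_i\in[\delta n,n]$.

For $\tau\in(0,1\wedge(\e/d))$, superadditivity and Lemma \ref{lm:face} give
\begin{align*}
\Lambda_L(x)&\ge\Lambda_L(u+\tau se_i)+\tau\Lambda_L(v-se_i)+(1-\tau)\Lambda_L(v)\\
&\ge\Lambda_L(u)+\Lambda_L(v)+\tau n\Bigl(\frac{\delta}{\bbar}\log\frac{\e}{d\tau}-3C_0\Bigr).
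\end{align*}
Fix $\tau$ so small that the last term equals $cn$ with $c>0$. The constant $c$ does not depend on $K$, $L$, or $\beta$. By superadditivity again, the skeleton of the path satisfies
\begin{equation}\label{gap}
\sum_j\Lambda_L(y_{j+1}-y_j)\le\Lambda_L(x)-cn.
\end{equation}

{\sl Step 2: a union bound.} Put $\eta=c/8$. By \eqref{greedy} and Markov's inequality, we can fix $L$ so that with probability at least $1-\e/2$,
\begin{equation}\label{trunc}
\max_{x_{0,n}}\sum_{t<n}|\w_{x_t}-\w^L_{x_t}|\le\eta n.
\end{equation}
There are at most $(K+1)^{d(n/K+1)}$ skeletons. Fix $K$ so that for large $n$ this number is at most $\exp\{n\min(\beta_0\eta,\eta^2/(4L^2))\}$.

For a fixed skeleton, $\sum_jF^L_{y_j,y_{j+1}}$ is a function of $n$ independent levels of weights, and each level changes it by at most $2L$. Its mean is at most $\sum_j\Lambda_L(y_{j+1}-y_j)$. By the bounded differences inequality, it exceeds this bound by more than $\eta n$ with probability at most $e^{-\eta^2n/(2L^2)}$. So with probability tending to one, uniformly in $\beta$,
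\begin{equation}\label{skeleton}
\sum_jF^L_{y_j,y_{j+1}}\le\sum_j\Lambda_L(y_{j+1}-y_j)+\eta n\qquad\text{for all skeletons.}
\end{equation}
By \eqref{shape}, with probability tending to one,
\begin{equation}\label{lower}
F^L_{0,x}\ge\Lambda_L(x)-\eta n\qquad\text{for all }x\in\V_n.
\end{equation}
This convergence is also uniform in $\beta\in[\beta_0,\bbar]$, because $F^L_{0,x}/n$ and $\Lambda_L(x)/n$ are Lipschitz in $1/\beta$ with constant $\log d$.

Suppose that \eqref{trunc}, \eqref{skeleton}, and \eqref{lower} hold, and let $x\in\cC_{n,\delta}$. Sum over the skeletons that satisfy \eqref{gap}. We find that the $Q^\beta_{0,x}$-probability of more than $\e n/K$ deficient blocks is at most
\[e^{\beta(5\eta-c)n}\le e^{-3\beta_0cn/8}.\]
Since $Q^\beta_g$ is a mixture of these point-to-point measures, the lemma follows.
\end{proof}

\end{document}
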